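\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Susp}{Susp}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Spaces close to the Cayley cone]{Alexandrov spaces of any dimension sufficiently close to the Cayley cone are singular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singularity of the cone over the Cayley plane survives every small Gromov--Hausdorff perturbation with a lower curvature bound, with a threshold that does not depend on the dimension of the perturbed space. Consequently, the closed Riemannian manifolds of all dimensions with $\sec\geq -1$, taken together, are not dense among compact Alexandrov spaces of curvature $\geq -1$. Moreover, there is an open set of spaces of directions none of which occurs in any limit of manifolds with a lower sectional curvature bound.
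\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

A finite-dimensional Gromov--Hausdorff limit of Riemannian manifolds with a uniform lower sectional curvature bound is an Alexandrov space \cite{BGP}. It is an old problem whether every Alexandrov space arises in this way. There are strong topological restrictions if the manifolds have the same dimension as the limit \cite{K1}. Collapse is much more flexible. It produces the quotients of closed manifolds by compact groups of isometries \cite{PWZ}, and it produces topological manifolds with no PL structure \cite{GQ}. It has nevertheless been conjectured that some Alexandrov spaces are not limits (see \cite{K2}).

The standard candidates are built from the Cayley plane $P=\mathbb{O}P^2$, with its symmetric metric scaled so that $1\leq\sec\leq4$. They are the spherical suspension $\Susp(P)$ and the Euclidean cone $C$ over $P$, which we call the \emph{Cayley cone}. Both have dimension $17$. Petersen, Wilhelm and Zhu \cite{PWZ} found an obstruction to approximating such suspensions by manifolds with $\sec\geq\delta>1/4$. Guijarro and Kapovitch \cite{GK} found a similar obstruction for asymptotic cones of open manifolds with $\sec\geq0$. For a general lower bound, Kapovitch showed that many dimensions would have to collapse.

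\begin{thm*}[Kapovitch \cite{K2}]
If $\Susp(P)$ is a limit of closed Riemannian $n$-manifolds with a uniform lower sectional curvature bound, then $n-17\geq 8$.
\end{thm*}

Here we consider the problem with no bound on the dimension at all: the dimensions of the approximating manifolds may tend to infinity. In this form the problem asks whether Riemannian manifolds are dense among Alexandrov spaces. The usual tools for studying collapse, namely Gromov's precompactness theorem, the fibration theorem and induction on the dimension of rescaled limits, all need a dimension bound. We show that the answer is negative.

\begin{theorem}\label{T:GAP}
For every $\kappa\geq 0$ there exists $\eps=\eps(\kappa)>0$ such that
\[
d_{GH}\big(M,\Susp(P)\big)\geq\eps
\]
for every closed Riemannian manifold $M$, of any dimension, with $\sec\geq-\kappa$.
\end{theorem}

We deduce this from a local stability theorem, which is our main result. Write $o$ for the vertex of $C$, $d$ for the distance of $P$, and $\Sigma_pX$ for the space of directions of an Alexandrov space $X$ at $p$.

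\begin{definition*}
A point $p\in X$ is a \emph{$\delta$-Cayley point} if there is a map $g\colon P\to\Sigma_pX$ such that $|\angle(g(\xi),g(\eta))-d(\xi,\eta)|\leq\delta$ for all $\xi,\eta\in P$.
\end{definition*}

\begin{theorem}\label{T:MAIN}
For every $\delta>0$ there exists $\eps=\eps(\delta)>0$ with the following property. Let $X$ be an Alexandrov space of any finite dimension with $\curv\geq-1$. If a ball $B(x,1)\subset X$ is at pointed Gromov--Hausdorff distance less than $\eps$ from $B(o,1)\subset C$, then $B(x,\delta)$ contains a $\delta$-Cayley point.
\end{theorem}

Because $\eps$ does not depend on the dimension, the obstruction persists when the space of directions is perturbed.

\begin{corollary}\label{C:OPEN}
There exists $\eps_0>0$ with the following property. If an Alexandrov space $X$ has a point $x$ with $d_{GH}(\Sigma_xX,P)<\eps_0$, then $X$ is not a pointed Gromov--Hausdorff limit of complete Riemannian manifolds with a uniform lower sectional curvature bound, whether or not their dimensions are bounded.
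\end{corollary}

\begin{remark}
Corollary~\ref{C:OPEN} applies to the suspensions of a nonempty $C^2$-open set of metrics on $P$ with $\sec>1$ and diameter less than $\pi/2$. These include metrics with no symmetry. For such spaces, even the statement for manifolds of fixed but arbitrary dimension uses the uniformity of $\eps$. Our constants are obtained by contradiction and are not effective.
\end{remark}

Our approach resembles an idea of Galaz-Garc\'ia, Guijarro and N\'u\~nez-Zimbr\'on \cite{GGN}. To understand a collapsing sequence of Alexandrov $3$-spaces, they lift it to the double branched covers, in which each cone over $\RR P^2$ unfolds to $\RR^3$. The monodromy of this unfolding is the group $\{\pm1\}$ of unit real numbers. The cones over $\mathbb{C}P^2$ and $\mathbb{H}P^2$ unfold in the same way to $\mathbb{C}^3$ and $\mathbb{H}^3$, and this is why they are limits of manifolds. We try to carry out the unfolding for an arbitrary sequence that converges to $C$. We prove that the flat octants of $C$ lift to suitable rescaled limits of the sequence. The monodromy of these lifts is a multiplicative map from the unit octonions to a group, and non-associativity forces it to be trivial. Thus nothing unfolds, and $C$ reappears at the next scale.

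The rescaled limits may be infinite-dimensional, and the main difficulty is to locate the new vertex in them. We do this with degree arguments. We also borrow several known techniques. These are the gradient flows of Perelman and Petrunin (see \cite{Pet}), the gradient push of \cite{KPT}, Plaut's generic points \cite{Pl}, and the flat strips of soul theory \cite{Per,Y}. The use of convex sets at distance $\pi/2$ and of their holonomy goes back to Gromoll and Grove \cite{GG}. The first step of Proposition~\ref{P:LIFT} is a version of Bony's propagation principle \cite{Bo}.

Section~\ref{S:PRELIM} contains background material. Section~\ref{S:LIFTS} studies lifts and their monodromy. In Section~\ref{S:OUTLINE} we reduce the results above to a rigidity theorem for limit spaces, whose proof occupies Sections~\ref{S:MIN}--\ref{S:VERTEX}.

\section{Preliminaries}\label{S:PRELIM}

\subsection*{Nonnegatively curved spaces}

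We write $|xy|$ or $|x,y|$ for distances, and we call a $1$-Lipschitz map \emph{short}. A \emph{segment} is a minimizing geodesic. Alexandrov spaces are complete and finite-dimensional. A \emph{nonnegatively curved space} is any complete geodesic space of curvature $\geq0$ in the comparison sense. It need not be locally compact. Our reference for such spaces is \cite{AKP}.

We use the following facts freely. Comparison angles are monotone, and hinge comparison holds. Segments do not branch. Adjacent angles add up to $\pi$, and the three angles formed by three segments at a point add up to at most $2\pi$. The function $|x\gamma(t)|^2-t^2$ is concave along any unit-speed local geodesic $\gamma$. The Busemann function $B_\rho(x)=\lim_{t\to\infty}(t-|x\rho(t)|)$ of a ray $\rho$ is convex, and
\[
B_\rho(x)\geq|\rho(0)x|\cos\alpha,
\]
where $\alpha$ is the angle between $\rho$ and any segment from $\rho(0)$ to $x$.

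We need two kinds of gradient flow. For the estimates below see \cite[Lemmas 1.3.3 and 2.1.4]{Pet}, and see \cite[Chapter 16]{AKP} for the infinite-dimensional setting.

First, a convex Lipschitz function $\varphi$ has a continuous downward gradient flow $\Phi^t$, $t\geq0$. Each $\Phi^t$ is short and fixes the minimum points of $\varphi$. For all $x,q$ and $t>0$,
\begin{equation}\label{E:FLOW}
\varphi(\Phi^tx)\leq\varphi(q)+|xq|^2/2t.
\end{equation}

Second, for $\lambda\geq1$ let $H_x^\lambda$ be the upward gradient flow of $\frac12\dist_x^2$ at time $\log\lambda$. We call it a \emph{homothety}. It satisfies
\begin{equation}\label{E:H}
|H_x^\lambda y,H_x^\mu y'|^2\leq\lambda^2|xy|^2+\mu^2|xy'|^2-\lambda\mu\big(|xy|^2+|xy'|^2-|yy'|^2\big).
\end{equation}
In Euclidean space this is an equality. It implies that $H_x^\lambda$ is $\lambda$-Lipschitz, and that it maps $\gamma(t)$ to $\gamma(\lambda t)$ if $\gamma$ is a segment from $x$ of length at least $\lambda t$.

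Let $\beta$ be a $1$-Lipschitz function. A \emph{$\beta$-ray} is a short curve $\rho$ defined on $[0,\infty)$ with $\beta(\rho(t))=\beta(\rho(0))+t$. Such a curve is a ray, and $\beta\geq\beta(\rho(0))+B_\rho$. If a $\beta$-ray starts at every point, then $\beta$ is therefore convex. In this case we also have
\begin{equation}\label{E:HB}
\beta(H_x^\lambda y)-\beta(x)\geq\lambda\big(\beta(y)-\beta(x)\big).
\end{equation}
To see this, let $\rho$ be a $\beta$-ray from $y$. Apply \eqref{E:H} with $\mu=1$ and $y'=\rho(t)$, use $|x\rho(t)|\geq t+\beta(y)-\beta(x)$, and let $t\to\infty$.

We fix a nonprincipal ultrafilter on $\mathbb N$. Limits of sequences are taken along it, and ``almost all $i$'' refers to it. The ultralimit of pointed complete geodesic spaces with $\curv\geq-\eps_i$, where $\eps_i\to0$, is a nonnegatively curved space.

\subsection*{The Cayley plane}

We recall some standard facts (see \cite[Chapter 3]{Be} and \cite{Ba}). All geodesics of $P$ are closed of length $\pi$. The diameter and the injectivity radius are both $\pi/2$. We write $\xi\perp\eta$ if $d(\xi,\eta)=\pi/2$. The sets $\xi^\perp$ are totally geodesic $8$-spheres of curvature $4$, and they are the lines of a projective plane. A \emph{frame} is a triple of mutually orthogonal points. Every orthogonal pair extends to a unique frame.

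The map $u\mapsto\exp_\xi(\pi u/2)$ from the unit sphere $S^{15}\subset T_\xi P$ to $\xi^\perp$ is the Hopf fibration, and it is a Riemannian submersion. Its fiber over $\eta$ is the unit sphere of an $8$-dimensional subspace $F(\xi,\eta)$, the tangent space of the line through $\xi$ and $\eta$. If $(\xi,\eta,\eta')$ is a frame, then $F(\xi,\eta')=F(\xi,\eta)^\perp$.

The great circle through unit vectors $u\in F(\xi,\eta)$ and $u'\in F(\xi,\eta')$ is horizontal. Hence any two points of $S^{15}$ are joined by three horizontal arcs: go from $F(\xi,\eta)$ to $F(\xi,\eta')$, return to the direction of the $F(\xi,\eta)$-component of the target, and then head for the target. The vectors $u,u'$ are tangent to a totally geodesic $\RR P^2$ of curvature $1$.

\subsection*{The Cayley cone}

We identify $P$ with the unit sphere of $C$. For $z=t\xi\in C$ we write $|z|=t$ and, if $t>0$, $[z]=\xi$. Put
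\[
b_\xi(z)=|z|\cos d(\xi,[z])\geq0.
\]
This is the Busemann function of the ray $t\mapsto t\xi$. The cone over a segment of $P$ is a flat sector. The $b_\xi$-rays from $z\neq o$ are the half-lines parallel to $\xi$ in the sectors over the segments from $[z]$ to $\xi$.

A \emph{quadrant} is the sector over a segment of length $\pi/2$. An \emph{octant} is the cone over a spherical triangle
\[
\{\exp_\xi(su+s'u'):s,s'\geq0,\ s^2+s'^2\leq\pi^2/4\},
\]
with $u,u'$ as above. Rays from $o$, quadrants and octants are called \emph{orthants}. An orthant is isometric to $\RR_+^k$. Its edges pass through mutually orthogonal points of $P$, its \emph{corners}, and the corresponding functions $b_\xi$ are its coordinates.

Fix a frame $(\xi_0,\xi_1,\xi_2)$. Every point of $C$ lies in an octant with these corners. We will need the following description of these octants.

\begin{itemize}
\item[$(*)$] The quadrants with corners $\xi_0\xi_1$, $\xi_1\xi_2$ and $\xi_0\xi_2$ can be labeled by unit octonions $x$, $y$ and $z$, respectively, so that three quadrants bound an octant exactly when $z=xy$.
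\end{itemize}

Indeed, $P$ is the set of Hermitian idempotent $3\times3$ octonionic matrices of trace one, and we may assume that the frame is diagonal. An octant consists of the matrices with diagonal entries $v_0^2,v_1^2,v_2^2$ and upper entries $v_0v_1x$, $v_1v_2y$, $v_0v_2z$, where $v_k\geq0$. Idempotence means that $z=xy$.

\begin{lem}\label{L:ORTHANT}
Let $O$ be an orthant, let $m$ be a point of its relative interior, and let $v\in O$. Suppose that $z\in C$ satisfies $|z|\leq|v|$, $|zm|\leq|vm|$, and $b_\xi(z)\geq b_\xi(v)$ for each corner $\xi$ of $O$. Then $z=v$.
\end{lem}

\begin{proof}
Complete the corners to a frame and put $\mathbf b=(b_{\xi_0},b_{\xi_1},b_{\xi_2})\colon C\to\RR^3$. This map preserves norms. Where its components are all positive, their gradients are the coordinate vectors of an octant, and so they are orthonormal. Hence $\mathbf b$ is short.

The hypotheses give $\mathbf b(z)=\mathbf b(v)$, and so $|zm|=|vm|$. If $v\neq m$, prolong the segment $vm$ in $O$ to a point $m'$ beyond $m$. Then $|m'z|\geq|m'v|=|m'm|+|mz|$. Since segments do not branch, $z=v$.
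\end{proof}

\begin{lem}\label{L:CONVEX}
Let $g$ be a continuous convex function on $C$, homogeneous of degree one, with $g\leq b_\nu$. Then $g=f\,b_\nu$ for some $f\in[0,1]$.
\end{lem}

\begin{proof}
Let $c$ be a unit-speed geodesic of $P$ with $c(0)=\nu$, and put $G=g\circ c$. Convexity gives $G(s-t)+G(s+t)\geq2G(s)\cos t$ for $0\leq t\leq\pi/2$. Since $G$ has period $\pi$, it follows that $G\geq0$. Hence $G(\pm\pi/2)=0$, and convexity gives $G(s)\leq G(0)\cos s$ for $|s|\leq\pi/2$. The first inequality, centered at $0$, now forces equality.
\end{proof}

\section{Lifts of the Cayley cone}\label{S:LIFTS}

In this section $Y$ is a nonnegatively curved space, $p\in Y$, and $\Theta\colon Y\to C$ is a short map with $\Theta(p)=o$. A \emph{lift} of a subset $E\subset C$ containing $o$ is a short map $Q\colon E\to Y$ with $Q(o)=p$ and $\Theta\circ Q=\id$. Lifts preserve distances. A lift of the ray through $\nu\in P$ is called a \emph{lifted ray over $\nu$}.

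\begin{lem}\label{L:UNIQUE}
Suppose that $C$ has a lift $j$.
\begin{itemize}
\item[(i)] The only lifted ray over $\nu$ is $t\mapsto j(t\nu)$.
\item[(ii)] If $\sigma$ is a short curve starting in $j(C\setminus\{o\})$ and $\Theta\circ\sigma$ is a unit-speed segment or ray, then $\sigma=j\circ\Theta\circ\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
For (ii), prolong $\Theta\circ\sigma$ slightly backwards and apply $j$ to the added piece. This prolongs both $\sigma$ and $j\circ\Theta\circ\sigma$ as local geodesics, because $\Theta$ is short. Hence the two curves coincide.

For (i), let $a$ be a lifted ray over $\nu$, and let $\alpha$ be its angle at $p$ with $t\mapsto j(t\nu)$. We must show that $\alpha=0$. Replace $Y$ by the ultralimit of the rescaled spaces $(nY,p)$. Replace $\Theta$ by the limit of $\Theta\circ H_p^n$, and $a$ and $j$ by the limits of their rescalings. The hypotheses are preserved. Let $B_\xi$ be the Busemann function of $t\mapsto j(t\xi)$, and put $y=a(1)$. We now have $B_\nu(y)=\cos\alpha$.

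For $x\in Y$, the function $z\mapsto|z|B_{[z]}(x)$ on $C$ is the limit, as $t\to\infty$, of the convex functions $(|tz|^2-|x,j(tz)|^2)/2t$. Also $B_\xi(x)\leq b_\xi(\Theta x)$, because $\Theta$ is short. If $\Theta x\neq o$, Lemma~\ref{L:CONVEX} gives a number $f(x)\in[0,1]$ such that
\[
B_\xi(x)=f(x)\,b_\xi(\Theta x)\qquad\text{for all }\xi\in P.
\]
Choose $\eta\perp\nu$, so that $B_\eta(y)=0$. Given $0<t<1$, let $x$ be the point at distance $t$ from $y$ on a segment from $y$ to $j(\tau\eta)$. For large $\tau$ we have $B_\eta(x)\geq t-t^2$. Since $b_\eta(\Theta x)\leq t$, this gives $f(x)\geq1-t$. Therefore
\[
B_\nu(y)\geq B_\nu(x)-t\geq(1-t)^2-t.
\]
Letting $t\to0$, we obtain $\alpha=0$.
\end{proof}

\begin{lem}\label{L:EXTEND}
Let $\widehat O=O\times\RR_+$ be a quadrant or an octant with face $O$. Let $Q$ be a lift of $O$, and let $u$ be a point of the relative interior of $O$. Suppose that there is a short curve $\rho$ from $Q(u)$ with $\Theta\rho(t)=(u,t)$ for all $t\geq0$. Then $Q$ extends to a lift of $\widehat O$.
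\end{lem}

\begin{proof}
Since $\Theta$ is short, $\rho$ makes an angle of at least $\pi/2$ with each direction of $Q(O)$ at $Q(u)$. These directions come in opposite pairs, so all the angles equal $\pi/2$. By hinge comparison, $Q$ and $\rho$ together define a lift of $E_0=O\cup(\{u\}\times\RR_+)$.

Suppose that this lift has been extended to a set $E$ with $E_0\subset E\subset\widehat O$, and let $x\in O$. For $v\in E$ and $\lambda\geq1$ with $x+\lambda(v-x)\in\widehat O$, put
\[
Q\big(x+\lambda(v-x)\big)=H^\lambda_{Q(x)}Q(v).
\]
By \eqref{E:H}, this is a well-defined short extension.

We check that it is a lift. The map $\Theta\circ Q$ is short and is the identity on $E_0$. Let $v$ lie in the new domain and put $z=\Theta Q(v)$. Comparing $v$ with distant points on the edges of $O$ and on $\{u\}\times\RR_+$, we get $b_\xi(z)\geq b_\xi(v)$ for every corner $\xi$ of $\widehat O$. Lemma~\ref{L:ORTHANT}, with $m=(u,1)$, gives $z=v$.

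Now apply this extension successively with $x=u\pm se$, where $s>0$ is small and $e$ runs through the coordinate vectors of $O$. After two or four steps the domain is $\widehat O$.
\end{proof}

Let $a$ be a lifted ray over $\nu$. A unit vector $w\in T_\nu P$ determines a quadrant with corner $\nu$. We use coordinates $(s,t)$ on it such that $(s,0)=s\nu$. Let $G(a)$ be the set of those $w$ whose quadrant has a lift extending $a$.

\begin{lem}\label{L:LIP}
Let $Q,Q'$ be lifts extending $a$ of the quadrants of $w,w'$. If $-w$ lies in the closure of $G(a)$, then
\[
|Q(s,t),Q'(s,t)|\leq t|w-w'|.
\]
In particular, $Q$ is then unique. If $G(a)$ contains a dense subset of the unit sphere of a subspace of $T_\nu P$, then it contains that whole sphere.
\end{lem}

\begin{proof}
Fix $s>0$. The angle between two of the rays $Q(s,\cdot)$ is at least the angle between the corresponding vectors, since $\Theta$ is short. Using a third lift, with direction $w''\in G(a)$, we see that the angle between $Q(s,\cdot)$ and $Q'(s,\cdot)$ is at most $2\pi-\angle(w,w'')-\angle(w',w'')$. This tends to $\angle(w,w')$ as $w''\to-w$. Hinge comparison gives the inequality. The last assertion follows because $Y$ is complete.
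\end{proof}

We call $\xi\in P$ \emph{full} if $G(a)$ contains the unit sphere of $F(\nu,\xi)$ for every $\nu\perp\xi$ and every lifted ray $a$ over $\nu$. The next lemma is the only place where non-associativity is used.

\begin{lem}\label{L:MONODROMY}
Let $(\xi_0,\xi_1,\xi_2)$ be a frame of full points, and let $a$ be a lifted ray over $\xi_0$.
\begin{itemize}
\item[(i)] Every octant with these corners has a lift extending $a$.
\item[(ii)] Every quadrant with corners $\xi_0,\xi_1$ has a unique lift extending $a$, and the resulting lifted ray over $\xi_1$ does not depend on the quadrant.
\end{itemize}
\end{lem}

\begin{proof}
Existence and uniqueness for quadrants follow from fullness and Lemma~\ref{L:LIP}. Since $\xi_2$ is full, Lemma~\ref{L:EXTEND} then gives (i).

Let $A_k$ be the set of lifted rays over $\xi_k$. Lifting the quadrant with corners $\xi_k,\xi_l$ and label $x$ defines a bijection $\tau_{kl}(x)\colon A_k\to A_l$. By (i) and $(*)$,
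\[
\tau_{02}(xy)=\tau_{12}(y)\circ\tau_{01}(x).
\]
Identify the three sets by means of $\tau_{01}(1)$ and $\tau_{12}(1)$. Setting $x=1$ or $y=1$, we see that the three maps $\tau_{kl}$ become a single map $\tau$. It takes values in a permutation group and satisfies $\tau(xy)=\tau(y)\tau(x)$. In particular, $\tau((xy)z)=\tau(x(yz))$.

Write a unit octonion as $z=\cos\theta+\ell\sin\theta$, with $\ell$ an imaginary unit. Choose orthonormal imaginary units $e,f$ such that $e$, $f$ and $ef$ are orthogonal to $\ell$. Then $e(f\ell)=-(ef)\ell$, so that $e(fz)=(ef)\bar z$. It follows that $\tau(z)=\tau(\bar z)=\tau(z)^{-1}$, and so $\tau(z^2)=\id$. Every unit octonion is a square. Hence $\tau$ is trivial.
\end{proof}

\begin{cor}\label{C:NONNEG}
Let $(\xi_0,\xi_1,\xi_2)$ be a frame of full points, and let $r$ be a lifted ray over a point of $\xi_0^\perp$. Then $B_r\geq0$.
\end{cor}

\begin{proof}
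Since $\xi_0$ is full, $r$ is an edge of a lifted quadrant $Q_+$ whose other edge $a$ lies over $\xi_0$. Write its direction at $\xi_0$ as $w=w_1\cos\alpha+w_2\sin\alpha$, where $w_k\in F(\xi_0,\xi_k)$ are unit vectors and $0\leq\alpha\leq\pi/2$.

Lift the octants determined by $(w_1,w_2)$ and $(-w_1,-w_2)$ so as to extend $a$. The second lift contains a lift $Q_-$ of the quadrant of $-w$. By Lemma~\ref{L:LIP}, the first contains $Q_+$. The two octants have the same face with corners $\xi_1,\xi_2$. By Lemma~\ref{L:MONODROMY}, the two lifts agree over $\xi_1$, and hence on this face. Thus $Q_-(0,t)=Q_+(0,t)=r(t)$.

For $s>0$ the rays $Q_\pm(s,\cdot)$ form a local geodesic. Letting $s\to0$, we find that $t\mapsto|x,r(|t|)|^2-t^2$ is concave on $\RR$ for every $x\in Y$. This function is even, so $|xr(t)|^2\leq t^2+|xp|^2$. Hence $B_r(x)\geq0$.
\end{proof}

A subset of a unit sphere is \emph{$1$-dense} if every point of the sphere makes an angle of at most $1$ with some point of the subset.

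\begin{prop}\label{P:LIFT}
Suppose that a lifted ray exists. Suppose also that $G(a)\cap F(\nu,\xi)$ is $1$-dense in the unit sphere of $F(\nu,\xi)$ whenever $\nu\perp\xi$ and $a$ is a lifted ray over $\nu$. Then $C$ has a lift.
\end{prop}

\begin{proof}
\emph{Step 1: all points are full.} Let $a$ be a lifted ray over $\nu$ and let $u\in G(a)\cap F(\nu,\eta)$. Complete $\nu,\eta$ to a frame $(\nu,\eta,\xi)$, and put $\mu=\exp_\nu(\pi u/4)$. The octants having the quadrant of $u$ as a face are parametrized by the unit vectors of $F(\mu,\xi)$, and also by those of $F(\nu,\xi)$. The two parametrizations differ by parallel transport.

Apply the hypothesis to the ray over $\mu$ in a lift of this quadrant, and use Lemma~\ref{L:EXTEND}. We obtain a $1$-dense set of unit vectors $w\in F(\nu,\eta)^\perp$ for which the quarter circle from $u$ to $w$ lies in $G(a)$. The closure $\overline G$ of $G(a)$ inherits this property at each of its points.

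For a unit vector $v$, put $m(v)=\max_{u\in\overline G}\langle v,u\rangle$. Suppose that the maximum is attained at $u\in F(\nu,\eta)$. Then $\langle v,w\rangle\leq0$ for a $1$-dense set of $w\in F(\nu,\eta)^\perp$. As $1<\pi/2$, this forces $v\in F(\nu,\eta)$. So every maximizer lies in the Hopf fiber of $v$.

It follows that the one-sided derivatives of $m$ along horizontal great circles vanish. Hence $m$ is constant, and $\overline G=S^{15}$. By Lemma~\ref{L:LIP}, $G(a)=S^{15}$.

\emph{Step 2: construction of the lift.} By Step 1, a lifted ray can be continued along any segment of $P$ by lifting the sector over that segment. The continuation is unique, because a continuation in the opposite direction exists and segments do not branch. By Lemma~\ref{L:MONODROMY}, the result depends only on the endpoints of the segment. Fix a lifted ray $a$ over $\nu$, and let $a_\zeta$ be its continuation to $\zeta\in P$.

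Given $\zeta,\zeta'\in P$, choose $\xi$ with $\zeta,\zeta'\in\xi^\perp$. There is an octant with corner $\xi$ that contains $\nu$ and $\zeta$. It is spanned by a segment from $\xi$ through $\nu$ to a point $\mu\in\xi^\perp$, and a segment of length $\pi/2$ in $\xi^\perp$ from $\mu$ through $\zeta$. The lift of this octant extending $a_\xi$ contains $a$, and hence also $a_\zeta$. So $a_\zeta$ is the continuation of $a_\xi$ to $\zeta$. The same holds for $\zeta'$.

Finally, lift an octant with corner $\xi$ that contains $\zeta$ and $\zeta'$, so as to extend $a_\xi$. This lift contains $a_\zeta$ and $a_{\zeta'}$. Thus $|a_\zeta(s),a_{\zeta'}(t)|=|s\zeta,t\zeta'|$, and $j(t\zeta)=a_\zeta(t)$ is a lift of $C$.
\end{proof}

\section{Outline of the proof of Theorem \ref{T:MAIN}}\label{S:OUTLINE}

We argue by contradiction, passing from one scale to the next. The following definition records what a rescaled limit inherits from the original approximation of $C$.

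\begin{definition*}
An \emph{admissible space} is a nonnegatively curved space $Y$, together with $1$-Lipschitz functions $\beta_\xi\colon Y\to\RR$ for $\xi\in P$ and short maps $\Theta_v\colon Y\to C$ for $v\in Y$, satisfying the following conditions.
\begin{itemize}
\item[(A1)] For every $\xi$, a $\beta_\xi$-ray starts at every point.
\item[(A2)] $\Theta_v(v)=o$, and $\beta_\xi(x)-\beta_\xi(v)\leq b_\xi(\Theta_vx)$ for all $v$, $x$ and $\xi$.
\item[(A3)] Let $\rho_n\colon[0,\infty)\to Y$ be short curves with $\rho_n(0)$ bounded. Let $f_1,f_2,\dots$ be functions, each of which is either the distance from a point or one of the $\beta_\xi$. Then there is a short curve $\rho$ such that, along a subsequence, $f_k\circ\rho_n\to f_k\circ\rho$ pointwise for every $k$.
\end{itemize}
A point $p\in Y$ is a \emph{vertex} if $C$ has a lift with respect to $(p,\Theta_p)$.
\end{definition*}

By (A2), a $\beta_\xi$-ray from $v$ is a lifted ray over $\xi$ with respect to $\Theta_v$. Using (A2) again, we obtain
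\begin{equation}\label{E:MONO}
\beta_\xi\text{ is nonincreasing along $\beta_\eta$-rays whenever }\eta\perp\xi.
\end{equation}

Condition (A3) is our substitute for local compactness. It holds whenever $Y$ is an ultralimit and the $\beta_\xi$ are ultralimits of $1$-Lipschitz functions. This is the countable saturation of ultralimits, that is, the usual diagonal argument, applied at rational times. Condition (A3) implies that any finite sum of the $\beta_\xi$ attains its minimum on each closed ball.

Rescalings of admissible spaces are admissible. So is the ultralimit of pointed admissible spaces $(Y_i,p_i)$. There we take the limits of $\beta_\xi-\beta_\xi(p_i)$, and the limits of $\Theta_{v_i}$ for one chosen sequence $v_i$ representing each point $v$.

We prove the following theorem in Sections~\ref{S:MIN}--\ref{S:VERTEX}.

\begin{thm}\label{T:RIGID}
There is a universal constant $\delta_0>0$ with the following property. Let $Y$ be admissible and let $q\in Y$. Suppose that there are $\beta_\xi$-rays $\gamma_\xi$ from $q$ whose comparison angles satisfy
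\[
\tilde\angle\,\gamma_\xi(1)\,q\,\gamma_\eta(1)\leq d(\xi,\eta)+\delta_0\qquad\text{for all }\xi,\eta\in P.
\]
Then $Y$ has a vertex.
\end{thm}

In the rest of this section we deduce the results of the introduction. Let $X_i$ be Alexandrov spaces with $\curv\geq-\eps_i$, where $\eps_i\to0$, and suppose that $(X_i,x_i)\to(C,o)$ in the pointed Gromov--Hausdorff sense. Let $R_i\to\infty$ sufficiently slowly, and choose points $z_i(\xi)\in X_i$ corresponding to $R_i\xi$. Then
\begin{equation}\label{E:MACRO}
R_i-|y_i,z_i(\xi_i)|\to b_\xi(y)\qquad\text{whenever }y_i\to y\in C\text{ and }\xi_i\to\xi.
\end{equation}

\begin{lem}\label{L:ADMISSIBLE}
Let $|p_ix_i|\to0$ and $r_i\to0$. Then the ultralimit $Y$ of $(r_i^{-1}X_i,p_i)$ is admissible, with
\[
\beta_\xi=\lim r_i^{-1}\big(|p_i,z_i(\xi)|-\dist_{z_i(\xi)}\big),\qquad
\Theta_v(y)=\lim H_{v_i}^{1/r_i}(y_i)\in C.
\]
Here $v_i$ and $y_i$ represent $v$ and $y$, and the second limit is taken without rescaling.
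\end{lem}

\begin{proof}
Limits of segments to $z_i(\xi)$ give (A1), and (A3) was explained above. Put $T=-\log r_i$ and $f=\frac12\dist_{v_i}^2$. A gradient curve $\alpha$ of $f$ starting in $B(v_i,Kr_i)$ satisfies $|v_i\alpha(t)|\leq Kr_ie^t$. The function $f$ is $(1+\eps_is^2)$-concave on $B(v_i,s)$. So the Lipschitz constant of $H_{v_i}^{1/r_i}$ on $B(v_i,Kr_i)$ is at most
\[
\exp\int_0^T\big(1+4\eps_iK^2r_i^2e^{2t}\big)\,dt\leq r_i^{-1}e^{2\eps_iK^2}.
\]
Hence $\Theta_v$ is well defined and short. Also $\Theta_v(v)=o$, since $|v_ix_i|\to0$.

Let $z=z_i(\xi)$ and $u(t)=|v_iz|-|\alpha(t)z|$. On $B(v_i,2K)$ the function $\dist_z$ is $c_i$-concave, with $c_i\to0$. Let $e$ be the direction of a segment from $\alpha(t)$ to $z$, and let $\theta$ be its angle with any segment from $\alpha(t)$ to $v_i$. Then
\[
u(t)\leq-|v_i\alpha(t)|\cos\theta+c_i|v_i\alpha(t)|^2.
\]
By the first variation formula and the definition of the gradient,
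\[
u'\geq\langle\nabla f,e\rangle\geq df(e)\geq u-c_iK^2r_i^2e^{2t}
\]
almost everywhere. Integration gives $u(T)\geq u(0)/r_i-c_iK^2$. Take $\alpha(0)=y_i$ and pass to the limit using \eqref{E:MACRO}. This gives (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
We may assume that $\delta\leq\delta_0$. Suppose that the theorem fails. After rescaling a sequence of counterexamples by factors that tend to infinity slowly, we obtain spaces $(X_i,x_i)$ as above with no $\delta$-Cayley point in $B(x_i,1)$.

For each $p\in B(x_i,1)$ and each $\xi$, choose a segment $\gamma_{p,\xi}$ from $p$ to $z_i(\xi)$. For $0<r\leq1$ put
\[
e_i(p,r)=\sup_{\xi,\eta}\Big(\tilde\angle\,\gamma_{p,\xi}(r)\,p\,\gamma_{p,\eta}(r)-d(\xi,\eta)\Big),
\]
with comparison angles taken in curvature $-\eps_i$. This quantity is nonincreasing in $r$. By \eqref{E:MACRO}, if $p_i\to o$ and $\xi_i\to\xi$, then $\gamma_{p_i,\xi_i}$ converges to the ray through $\xi$. So we can choose $s_i\to0$ with $e_i(x_i,s_i)\leq\delta$ for almost all $i$. Put $D_i=s_i^{-1/2}$.

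Start from the pair $(x_i,s_i)$. Whenever possible, replace the current pair $(p,r)$ by a pair $(p',r/2)$ with
\begin{equation}\label{E:STEP}
|pp'|\leq D_ir\qquad\text{and}\qquad e_i(p',r/2)\leq\delta.
\end{equation}
All points obtained in this way lie within $2D_is_i\to0$ of $x_i$.

Suppose that for almost all $i$ the process stops, at a pair $(p_i,r_i)$. The space $Y$ of Lemma~\ref{L:ADMISSIBLE} then satisfies the hypothesis of Theorem~\ref{T:RIGID}, so it has a vertex $v$. Let $v_i$ be the sequence that defines $\Theta_v$. For any $\xi_i\to\xi$, the rescaled segments $\gamma_{v_i,\xi_i}$ converge to a lifted ray over $\xi$, by the definition of $\Theta_v$. By Lemma~\ref{L:UNIQUE}, this ray belongs to the lift of $C$. Hence $e_i(v_i,r_i/2)\to0$. Since $|p_iv_i|/r_i$ is bounded, $(v_i,r_i/2)$ satisfies \eqref{E:STEP} for almost all $i$. This is a contradiction.

So for almost all $i$ the process yields an infinite sequence $(p^k,r^k)$ in $X_i$. The points $p^k$ converge to a point $p$, and $|p^kp|\leq2D_ir^k$. Put $t_k=\sqrt{r^k}$. The spaces $(t_k^{-1}X_i,p)$ converge to the tangent cone at $p$, and the points $\gamma_{p^k,\xi}(t_k)$ converge to a unit vector $g(\xi)$. By monotonicity of $e_i$,
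\[
\angle(g(\xi),g(\eta))\leq d(\xi,\eta)+\delta.
\]
Monotonicity between the scales $t_k$ and $1$ gives $\angle(g(\xi),g(\eta))\geq d(\xi,\eta)-\delta$ for all $\xi,\eta$, provided that $i$ is large. Thus $p$ is a $\delta$-Cayley point, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:OPEN} and Theorem~\ref{T:GAP}]
A Riemannian manifold has no $\frac1{10}$-Cayley point. Indeed, four equally spaced points on a closed geodesic of $P$ would give a Euclidean quadrilateral with squared sides less than $0.75$ and squared diagonals greater than $1.8$. But in a Euclidean quadrilateral the sum of the squared diagonals is at most the sum of the squared sides.

Choose $\eps_0$ so that $d_{GH}(\Sigma,P)<\eps_0$ implies that the unit ball of the cone over $\Sigma$ is within $\frac12\eps(\frac1{10})$ of $B(o,1)$. If $X$ is a limit of manifolds with a uniform lower curvature bound, then each tangent cone of $X$ is a limit of manifolds with $\sec\geq-1$. So Theorem~\ref{T:MAIN} gives Corollary~\ref{C:OPEN}. Theorem~\ref{T:GAP} follows by applying the corollary at a pole of $\Susp(P)$.
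\end{proof}

\section{Minimum sets}\label{S:MIN}

We say that pointed admissible spaces $(Y_i,p_i)$ \emph{converge to a vertex} if the base point $p_\infty$ of their ultralimit $Y_\infty$ is a vertex. We assume this throughout the section, and we denote the lift of $C$ by $j$.

\begin{lem}\label{L:LIMITS}
Let $v_i\to p_\infty$ and $\xi_i\to\xi$. Put $\Theta=\lim\Theta_{v_i}$ and $\beta=\lim(\beta_{\xi_i}-\beta_{\xi_i}(p_i))$.
\begin{itemize}
\item[(i)] $\Theta\circ j=\id$.
\item[(ii)] Lifted rays over $\xi_i$ with respect to $\Theta_{v_i}$ converge to $t\mapsto j(t\xi)$.
\item[(iii)] $\beta\leq b_\xi\circ\Theta$ and $\beta\circ j=b_\xi$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{L:UNIQUE}, the $\beta_\zeta$-ray from $p_\infty$ is $t\mapsto j(t\zeta)$, for every $\zeta$. The map $\Theta$ satisfies (A2) at $p_\infty$, so (i) follows. Lemma~\ref{L:UNIQUE}, applied to $\Theta$, gives (ii). The inequality in (iii) is the limit of (A2). Finally, $\beta$ is $1$-Lipschitz, and $\beta(j(t\xi))=t$ by (ii). Hence $\beta\circ j\geq b_\xi$.
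\end{proof}

To use degree theory, we need continuous approximations of $j$.

\begin{lem}\label{L:APPROX}
Let $\eta\in P$ and let $K\subset\{b_\eta>0\}$ be compact. Then there are uniformly Lipschitz maps $j_i\colon K\to Y_i$ that converge to $j|_K$.
\end{lem}

\begin{proof}
For $x,y\in C$, let $h_x^\lambda y$ be the endpoint of a segment from $x$ through $y$ of length $\lambda|xy|$, when there is one. In that case \eqref{E:H} shows that
\[
H_{x_i}^\lambda y_i\to j(h_x^\lambda y)\qquad\text{whenever }x_i\to j(x)\text{ and }y_i\to j(y).
\]

Choose $y\neq o$, and choose points $x^1,\dots,x^{17}$ near $y$ in linearly independent directions. The map
\[
(t_1,\dots,t_{17})\mapsto h_{x^{17}}^{1+t_{17}}\cdots h_{x^1}^{1+t_1}y
\]
embeds a small cube $[0,s]^{17}$ smoothly in $C$. The same formula with homotheties of $Y_i$ gives uniformly Lipschitz approximations of $j$ on the image $U$ of this cube. Using an isometry and a dilation of $C$, we may arrange that $\eta$ is an interior point of $U$.

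Each $z\in K$ is joined to $\eta$ by a unique segment, which depends smoothly on $z$. For large $\lambda$ we can therefore write $z=h_\eta^\lambda z'$, with $z'\in U$ a Lipschitz function of $z$. Define $j_i(z)$ by applying $H_{y_i}^\lambda$ to the approximation of $j(z')$, where $y_i\to j(\eta)$.
\end{proof}

\begin{lem}\label{L:SUBLEVEL}
Let $\xi_i\in P$. Let $v_i\in Y_i$ be at bounded distance from $p_i$, with $\beta_{\xi_i}(v_i)\leq\beta_{\xi_i}(p_i)$. Put $Z_i=\{\beta_{\xi_i}\leq\beta_{\xi_i}(v_i)\}$. Then $\dist(p_i,Z_i)\to0$.
\end{lem}

\begin{proof}
Let $\xi=\lim\xi_i$, and let $Z$ be the set of those $z\in C$ for which $j(z)$ is a limit of points of $Z_i$. This set is closed. By Lemma~\ref{L:LIMITS}(iii), it lies in the cone over $\xi^\perp$. We must show that $o\in Z$.

We first show that $Z$ is nonempty. Suppose that $|p_iv_i|\leq D$, and put $\theta=(\lim\Theta_{v_i})\circ j$. Then $|\theta z|\leq|z|+D$, and (A2) gives $b_{[z]}(\theta z)\geq|z|-D$. So $d([\theta z],[z])\to0$ uniformly as $|z|\to\infty$.

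Choose $\eta_i\perp\xi_i$ with limit $\eta$. For large $R$, use Lemma~\ref{L:APPROX} to define
\[
w\mapsto\exp_\eta^{-1}\big[\Theta_{v_i}\,j_i(R\exp_\eta w)\big],\qquad w\in T_\eta P,\quad|w|\leq1.
\]
For almost all $i$ this map is continuous and within $1/2$ of the identity. Hence it takes the value $\exp_\eta^{-1}\eta_i$. By (A2), the corresponding point $j_i(R\exp_\eta w)$ lies in $Z_i$. Thus $Z\neq\emptyset$.

Suppose now that $o\notin Z$. The set $Z$ has two properties.
\begin{itemize}
\item[(a)] If $z\in Z$, $\zeta\perp\xi$ and $d([z],\zeta)<\pi/2$, then $Z$ contains the $b_\zeta$-ray from $z$.
\item[(b)] If $z,z'\in Z$ and $d([z],[z'])<\pi/2$, then $Z$ contains the segment $zz'$.
\end{itemize}
To prove (a), choose $\zeta_i\perp\xi_i$ with limit $\zeta$, and take $\beta_{\zeta_i}$-rays from points of $Z_i$ that converge to $j(z)$. These rays lie in $Z_i$ by \eqref{E:MONO}. By Lemma~\ref{L:LIMITS}(iii), $\lim\Theta_{p_i}$ maps their limit onto the $b_\zeta$-ray from $z$. Now apply Lemma~\ref{L:UNIQUE}(ii). Property (b) follows in the same way from the convexity of $Z_i$.

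Let $c$ be a unit-speed geodesic in $\xi^\perp$ whose cone meets $Z$, and put $r(s)=\inf\{r:r\,c(s)\in Z\}$. Apply (a) with $\zeta=c(s\pm\varphi)$ and let $\varphi\to\pi/2$. This gives
\[
r(s+t)\leq r(s)/\cos t\qquad\text{for }|t|<\pi/2.
\]
Subdividing, we get $r(s+t)\leq r(s)/\cos^n(t/n)$ for all large $n$. Hence $r$ is a finite positive constant. But by (b), $Z$ contains the midpoint $r\cos(\frac12)\,c(\frac12)$ of the chord from $r\,c(0)$ to $r\,c(1)$. This is a contradiction.
\end{proof}

\begin{prop}\label{P:FRAME}
Let $(\xi_0,\xi_1,\xi_2)$ be a frame. For almost all $i$, the functions $\beta_{\xi_0}$, $\beta_{\xi_1}$ and $\beta_{\xi_2}$ have a common minimum point in $Y_i$.
\end{prop}

\begin{proof}
Write $\beta_k$ and $b_k$ for $\beta_{\xi_k}$ and $b_{\xi_k}$. All assertions below hold for almost all $i$, and we often omit the index $i$.

\emph{Step 1: one function.} Apply Lemma~\ref{L:SUBLEVEL} to a minimum point of $\beta_k$ on the closed unit ball about $p_i$. It shows that this minimum is also attained in the open ball. By convexity it is a global minimum.

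Normalize so that $\min\beta_k=0$, and put $W_k=\{\beta_k=0\}$. Then $\dist(p_i,W_k)\to0$, so $\beta_k$ still converges to $b_k$ on $j(C)$. By \eqref{E:MONO} and Lemma~\ref{L:LIMITS}(ii), every point of $j(\xi_k^\perp)$ is a limit of points of $W_k$.

\emph{Step 2: two functions.} For $z\in C$ with $b_2(z)>0$, let $\kappa_0(z)$ and $\kappa_1(z)$ be the components of $\exp_{\xi_2}^{-1}[z]$ in $F(\xi_2,\xi_0)$ and $F(\xi_2,\xi_1)$. Then $\kappa_k(z)=0$ if and only if $b_k(z)=0$. Take points $v_0\in W_0$ and $v_1\in W_1$ converging to $p_\infty$, and put
\[
\Gamma(x)=\kappa_0(\Theta_{v_0}x)+\kappa_1(\Theta_{v_1}x)\in T_{\xi_2}P
\]
wherever this is defined. By (A2), every zero of $\Gamma$ lies in $W_0\cap W_1$.

Let $D\subset T_{\xi_2}P$ be the closed ball of radius $\frac\pi2-\frac1{10}$. For $t>0$, use Lemma~\ref{L:APPROX} to define $\Delta_t(w)=j_i(t\exp_{\xi_2}w)$ on $D$. By Lemma~\ref{L:LIMITS}(i), $\Gamma\circ\Delta_t$ converges uniformly to the identity. So it has degree one about $0$, and in particular it has a zero. Since $t$ is arbitrary, $\dist(p_i,W_0\cap W_1)\to0$. The same holds for the other two pairs.

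\emph{Step 3: three functions.} By Step 2, we may choose $v_0\in W_0\cap W_2$ and $v_1\in W_1\cap W_2$ in the definition of $\Gamma$. Then $b_2\circ\Theta_{v_k}\geq\beta_2$ by (A2). So $\Gamma$ is defined and continuous on the whole set $\{\beta_2>0\}$.

Let $\Delta=\Delta_1$. By Step 1 we may assume the following:
\begin{itemize}
\item $\Delta(D)\subset B(v_0,2)$, and $\beta_2>\frac1{20}$ on $\Delta(D)$;
\item $\Delta(\partial D)$ lies within $\frac18$ of $W_2$;
\item $\max(\beta_0,\beta_1)>\frac12$ on $\Delta(\partial D)$.
\end{itemize}

Fix such an $i$, let $0<s<\frac1{20}$, and let $\Phi^t$ be the downward gradient flow of the convex function $\max(\beta_2,s)$. The flow fixes $\{\beta_2\leq s\}$ pointwise, so $\beta_2\geq s$ on $\Phi^t\Delta(D)$. It is short and fixes $W_2$, so it moves the points of $\Delta(\partial D)$ by at most $\frac14$. In particular, these points never reach $W_0\cap W_1$.

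Thus $\Gamma\circ\Phi^t\circ\Delta$ is a homotopy with no zeros on $\partial D$. It therefore has a zero for every $t$. Taking $t=2/s$ and using \eqref{E:FLOW} with $q=v_0$, we find a point of $W_0\cap W_1\cap B(v_0,2)$ at which $\beta_2\leq2s$. Hence the infimum of $\beta_0+\beta_1+\beta_2$ on $B(v_0,2)$ is zero. By (A3), this sum has a zero.
\end{proof}

\section{Parallel rays}\label{S:PARALLEL}

We now produce lifted quadrants by transporting rays around loops in a minimum set. Let $Y$ be admissible, and suppose that $\beta=\beta_\xi$ attains its minimum, which we normalize to be $0$. The minimum set $W$ is closed and convex, so it is a complete geodesic space.

Following Plaut \cite{Pl}, for $x\in W$ we call a point $y\in W\setminus\{x\}$ \emph{$x$-straight} if there are points $z_n\in W\setminus\{y\}$ with
\[
z_n\to y\qquad\text{and}\qquad\frac{|xz_n|-|xy|}{|yz_n|}\to1.
\]
The $x$-straight points form a $G_\delta$ subset of $W$. This subset is dense, because it contains the interior of every segment in $W$ that ends at $x$.

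\begin{lem}\label{L:TRANSPORT}
Let $y$ be $x$-straight, and let $\rho$ be a $\beta$-ray from $y$. Then there is a $\beta$-ray $\rho'$ from $x$ with $|\rho(t)\rho'(t)|\leq|xy|$ for all $t$.
\end{lem}

\begin{proof}
Put $s_n=|yz_n|$ and $\lambda_n=|xz_n|/s_n$, and define
\[
\rho_n(t)=H_{z_n}^{\lambda_n}\rho(t/\lambda_n).
\]
These curves are short, and $\beta(\rho_n(t))\geq t$ by \eqref{E:HB}. By \eqref{E:H} and straightness,
\[
|\rho_n(0)x|^2\leq\lambda_n\big(|xy|^2-(|xz_n|-s_n)^2\big)\to0.
\]

Since $B_\rho(x)\leq\beta(x)=0$, the angle at $y$ between $\rho$ and a segment $yx$ is at least $\pi/2$. The angle between the segments $yx$ and $yz_n$ tends to $\pi$. So the angle between $\rho$ and $yz_n$ is at most $\pi/2+\vartheta_n$, with $0\leq\vartheta_n\to0$. Hinge comparison and the values of $\beta$ give
\[
t^2\leq|z_n\rho(t)|^2\leq s_n^2+t^2+2\vartheta_ns_nt.
\]
Substituting these bounds in \eqref{E:H}, we obtain
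\begin{align*}
|\rho_n(t)\rho(t)|^2&\leq\frac{(\lambda_n-1)^2}{\lambda_n}t^2+\lambda_n(\lambda_n-1)|z_n\rho(t/\lambda_n)|^2-(\lambda_n-1)|z_n\rho(t)|^2\\
&\leq|xz_n|^2+2\vartheta_n|xz_n|\,t.
\end{align*}
Now apply (A3) to $\beta$ and to the distances from $x$ and from the points $\rho(t)$ with $t$ rational.
\end{proof}

\begin{prop}\label{P:DENSE}
Let $(Y_i,p_i)$ converge to a vertex. Let $\nu_i\perp\xi_i$ have limits $\nu$ and $\xi$, and suppose that $\beta_{\xi_i}$ attains its minimum at $p_i$. Let $a_i$ be a lifted ray over $\nu_i$ with respect to $\Theta_{p_i}$. Then every unit vector of $F(\nu,\xi)$ is a limit of vectors in $G(a_i)\cap F(\nu_i,\xi_i)$.
\end{prop}

\begin{proof}
Put $\Theta=\lim\Theta_{p_i}$, and let $W_i$ be the minimum set of $\beta_{\xi_i}$. By (A2), $W_i$ contains all lifted rays over points of $\xi_i^\perp$. By Lemma~\ref{L:LIMITS}(ii), each point of $j(\xi^\perp)$ is a limit of points of $W_i$, and $a_i(1)\to j(\nu)$.

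For a unit vector $u\in T_\xi P$, put $h(u)=\exp_\xi(\pi u/2)$. Let $\sigma_u$ be the $b_\xi$-ray from $h(u)$ in the quadrant of $u$. By Lemma~\ref{L:LIMITS}(iii), if $\beta_{\xi_i}$-rays start at points converging to $j(\zeta)$, with $\zeta\perp\xi$, then $\Theta$ maps their limit to some $\sigma_u$ with $h(u)=\zeta$.

As $t\to\infty$, we have $|\sigma_u(t)\sigma_{u'}(t)|\to|u-u'|$. Suppose that
\begin{equation}\label{E:PARALLEL}
|\sigma_u(t)\sigma_{u'}(t)|\leq|\sigma_u(0)\sigma_{u'}(0)|\qquad\text{for all }t.
\end{equation}
Then $\angle(u,u')\leq d(h(u),h(u'))$. If the latter distance is less than $\pi/2$, it follows that $u'$ is obtained from $u$ by lifting the segment from $h(u)$ to $h(u')$ horizontally to the Hopf fibration.

Consider geodesic polygons $\nu=\zeta_0,\zeta_1,\dots,\zeta_m=\nu$ in $\xi^\perp$ with sides shorter than $\pi/2$. Their holonomies form a group of isometries of the fiber $h^{-1}(\nu)$. This group is transitive, since any two points of $S^{15}$ are joined by horizontal arcs. Choose countably many polygons whose holonomies are dense in it.

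For each of these polygons, choose points $y_i^k\in W_i$ converging to $j(\zeta_k)$, in decreasing order of $k$. Start with $y_i^m=a_i(1)$, and take $y_i^k$ to be $y_i^{k+1}$-straight. By Baire's theorem, we can use the same point $y_i^0$ for all the polygons.

Choose $\beta_{\xi_i}$-rays from the points $y_i^0$. They determine a vector $u_0\in h^{-1}(\nu)$. Transport these rays along one of the polygons by Lemma~\ref{L:TRANSPORT}. Each step satisfies \eqref{E:PARALLEL} in the limit. We obtain $\beta_{\xi_i}$-rays $\rho_i$ from $a_i(1)$ with $\Theta_{p_i}\circ\rho_i\to\sigma_u$, where $u$ is the image of $u_0$ under the holonomy of the polygon. These vectors $u$ are dense in $h^{-1}(\nu)$.

By (A2), $\Theta_{p_i}\circ\rho_i$ is a $b_{\xi_i}$-ray from $\nu_i$. Its initial direction lies in $F(\nu_i,\xi_i)$, and it belongs to $G(a_i)$ by Lemma~\ref{L:EXTEND}. So the limits of vectors in $G(a_i)\cap F(\nu_i,\xi_i)$ are dense in the unit sphere of $F(\nu,\xi)$. They also form a closed set.
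\end{proof}

\section{Existence of a vertex}\label{S:VERTEX}

\begin{lem}\label{L:CRITERION}
Let $(Y_i,p_i)$ converge to a vertex, and suppose that every $\beta_\xi$ attains its minimum at $p_i$. Then $p_i$ is a vertex for almost all $i$.
\end{lem}

\begin{proof}
Otherwise, for almost all $i$, Proposition~\ref{P:LIFT} provides $\nu_i\perp\xi_i$ and a lifted ray $a_i$ over $\nu_i$ such that $G(a_i)\cap F(\nu_i,\xi_i)$ is not $1$-dense. This contradicts Proposition~\ref{P:DENSE}.
\end{proof}

We first treat the case in which the hypothesis of Theorem~\ref{T:RIGID} holds at all scales. This determines the constant $\delta_0$.

\begin{prop}\label{P:ALLSCALES}
There exists $\delta_0>0$ with the following property. Let $Y$ be admissible, and let $\gamma_\xi$ be $\beta_\xi$-rays from $p\in Y$ with $\angle(\gamma_\xi,\gamma_\eta)\leq d(\xi,\eta)+\delta_0$ for all $\xi,\eta$. Then $p$ is a vertex.
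\end{prop}

\begin{proof}
Suppose that $(Y_i,p_i)$ are counterexamples with constants $\delta_i\to0$. By hinge comparison, the limits of the rays $\gamma_\xi$ define a lift of $C$. So $(Y_i,p_i)$ converges to a vertex. This remains true after any rescaling of the $Y_i$.

By Lemma~\ref{L:CRITERION}, for almost all $i$ some $\beta_{\xi_i}$ is not minimal at $p_i$. Choose a nonempty closed sublevel set $Z_i$ of $\beta_{\xi_i}$ that does not contain $p_i$, and rescale so that $\dist(p_i,Z_i)=1$. Lemma~\ref{L:SUBLEVEL}, applied to points $v_i\in Z_i\cap B(p_i,2)$, gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:RIGID}]
Take $\delta_0$ from Proposition~\ref{P:ALLSCALES}, and put $Y_i=i^{-1}Y$. By monotonicity of comparison angles, the ultralimit of $(Y_i,q)$ satisfies the hypothesis of that proposition. Hence $(Y_i,q)$ converges to a vertex.

By Proposition~\ref{P:FRAME}, there is a point $p\in Y$ at which the three functions of some frame are minimal. The sequence $(Y_i,p)$ has the same ultralimit as $(Y_i,q)$, so it also converges to a vertex. Let $S$ be the set of those $\xi\in P$ for which $\beta_\xi$ is minimal at $p$. We show that $S=P$.

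Every $\xi\in S$ is full with respect to $(p,\Theta_p)$. Indeed, let $a$ be a lifted ray over $\nu\perp\xi$. The set $G(a)$ is unchanged by rescaling. So Proposition~\ref{P:DENSE} shows that $G(a)\cap F(\nu,\xi)$ is dense in the unit sphere of $F(\nu,\xi)$. By Lemma~\ref{L:LIP}, it is the whole sphere.

Suppose that $S$ contains a frame $(\xi_0,\xi_1,\xi_2)$. Let $\eta\perp\xi_0$, and let $r$ be a $\beta_\eta$-ray from $p$. By Corollary~\ref{C:NONNEG},
\[
\beta_\eta-\beta_\eta(p)\geq B_r\geq0.
\]
Thus $\xi_0^\perp\subset S$. Each $\eta\in\xi_0^\perp$ therefore belongs to a frame $(\eta,\xi_0,\eta')$ contained in $S$, and the same argument gives $\eta^\perp\subset S$. The lines $\eta^\perp$ with $\eta\in\xi_0^\perp$ cover $P$. Hence $S=P$.

By Lemma~\ref{L:CRITERION}, $p$ is a vertex of some $Y_i$, and therefore of $Y$. This proves Theorem~\ref{T:RIGID}, and with it Theorems~\ref{T:GAP} and~\ref{T:MAIN} and Corollary~\ref{C:OPEN}.
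\end{proof}

\end{document}
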